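\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Fuk}{\mathcal{F}uk}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\Ap}{\mathrm{Ap}}

\title{Dehn twists in plumbings satisfy only the braid relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Keating proved that relations between Dehn twists descend from a Lefschetz stabilisation to the surface that it stabilises. Plumbings of $T^*S^n$s are one of her two main classes of examples, and for these we find all the relations: for every $n\geq 2$ and every graph, the twists generate the Artin group of the graph. For a connected graph this remains true after an exact embedding into an arbitrary Liouville domain, so it applies to every tree of Lagrangian spheres. The proof adapts the harmonic heights recently used for the $K(\pi,1)$ conjecture, and shows that a $t$--structure detects the positive Artin monoid. It follows that every Artin group is a subgroup of a symplectic mapping class group in each even dimension from four onwards.
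\end{abstract}

\maketitle

\section{Introduction and statement of the main theorem}

Dehn twists in disjoint Lagrangian spheres commute, and twists in two spheres which meet transversally in one point satisfy the braid relation. Given finitely many Lagrangian spheres in a Liouville domain $M$, do their twists satisfy any further relations in $\pi_0\Symp^c(M)$? The answer is no for an $A_k$ chain \cite{KS}, and for two non-isomorphic spheres whose Floer cohomology has rank at least two \cite{K14}. The algebraic version of the question has the same answer for $ADE$ configurations of spherical objects of dimension at least two \cite{BT,QW,NV}, and for the $2$--Calabi--Yau category of affine type $A$ \cite{IUU}.

For more general configurations, the main result is Keating's comparison with surfaces \cite{K22}. Start with exact curves $v_i$ on a Liouville surface $\Sigma$. A Lefschetz stabilisation replaces $\Sigma$ by the total space of a Lefschetz fibration with fibre $\Sigma$, in which the list of the $v_i$ occurs twice as the list of vanishing cycles, and replaces each $v_i$ by a matching sphere. Suppose that $(M,\{V_i\})$ is obtained by iterating this. Keating's theorem says that every relation between the $\tau_{V_i}$ also holds between the $\tau_{v_i}$ in the mapping class group $\Mod(\Sigma,\partial)$. As she observes, the converse fails already for small plumbings, so this does not say what the relations are. We determine them for the following configurations.

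\begin{dfn}
A \emph{configuration} in a Liouville domain $(M^{2n},\lambda)$ is a finite collection $\{V_i\}_{i\in I}$ of Lagrangian spheres in the interior of $M$, meeting transversally and without triple points. Its \emph{graph} $\Gamma$ has vertex set $I$ and one edge for each intersection point. The configuration is \emph{exact} if $\lambda$ integrates to zero over every loop in $\bigcup V_i$.
\end{dfn}

\begin{exm}\emph{Plumbings.}
The zero-sections in a plumbing of $T^*S^n$s form an exact configuration. The graph may have cycles and multiple edges, and the gluing data are arbitrary. The configuration stays exact under any exact embedding of the plumbing into another Liouville domain.
\end{exm}

\begin{exm}\emph{Trees.}
If $n\geq2$ and $\Gamma$ is a tree, then $\bigcup V_i$ is simply connected, so the configuration is automatically exact.
\end{exm}

\begin{exm}\emph{Stabilisations.}
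The matching spheres in a Lefschetz stabilisation meet only in the central fibre. Thus any stabilisation of a configuration is a configuration with the same graph, and it is exact if the original one is.
\end{exm}

The \emph{Artin group} $A_\Gamma$ has a generator $\sigma_i$ for each vertex. Its relations are $\sigma_i\sigma_j=\sigma_j\sigma_i$ if no edge joins $i$ to $j$, and $\sigma_i\sigma_j\sigma_i=\sigma_j\sigma_i\sigma_j$ if exactly one edge does. Two or more edges impose no relation. By \cite[Appendix A]{S99}, there is a homomorphism
\[
\rho\colon A_\Gamma\longrightarrow \pi_0\Symp^c(M),\qquad \sigma_i\longmapsto\tau_{V_i}.
\]

\begin{thm}\label{thm:main}
Let $n\geq2$, and let $\{V_i\}$ be an exact configuration in a Liouville domain $M^{2n}$, with connected graph $\Gamma$. Then $\rho$ is injective.

If $\Gamma$ is not a Dynkin diagram of type $A$, $D$ or $E$, then more is true: for every $g\neq1$ in $A_\Gamma$ there is an $i$ such that $\rho(g)(V_i)$ and $V_i$ are not isomorphic in $\Fuk(M)$.
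\end{thm}

For exact configurations this is the strongest possible form of Keating's theorem. Every relation between the $\tau_{V_i}$ follows from the braid relations. It therefore holds for every system of curves with graph $\Gamma$ on every surface, whether or not $M$ is a stabilisation of that surface. There is no assumption on $c_1(M)$, and the second statement concerns the compact Fukaya category of $M$ itself, where the categorical theorem of \cite{K22} uses a larger domain.

The algebraic core of the proof is Theorem \ref{thm:positive}. It says that a product of $2$--spherical twists preserves the non-negative half of the standard $t$--structure only if it is a positive element of the Artin group. The method comes from OpenAI's proofs of the $K(\pi,1)$ conjecture and the parabolic intersection conjecture \cite{O1,O2}. From these papers we take the poset of spherical cosets, the height given by harmonic extension of a dimension vector, the use of convexity for dimension vectors of subobjects, and the plan of lowering a path. Testing positive divisors on an extremal cohomology object goes back to Brav and Thomas \cite{BT}.

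It is shown in \cite{O2} that an Artin group acts faithfully on complexes over a graded zigzag algebra with additional `frame' vertices, in characteristic zero. The frame can be removed using the description of centres in \cite{O1}, so we do not claim faithfulness for such zigzag algebras as new. Theorem \ref{thm:positive} also identifies the positive monoid, and it needs no frame, no internal grading, no formality and no assumption on the field. This suits the geometry: $M$ need not contain a sphere that could serve as a frame, and for $n=2$ the Floer algebra over $\Z/2$ is not formal even for $D_4$ \cite{EL}. The new steps are Lemmas \ref{lma:faces} and \ref{lma:ties}. They take the place of the two-point estimate and the isolated-layer obstruction of \cite{O1}, and they let us treat one cohomological degree at a time.

Section \ref{sec:cor} contains some applications. Here is one, which was proved for right-angled Artin groups in \cite{K22}.

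\begin{cor}[Corollary \ref{cor:all}]
For every Artin group $A$ of finite rank and every $n\geq2$, there is a simply connected Weinstein domain $M^{2n}$ such that $A$ embeds into $\pi_0\Symp^c(M)$.
\end{cor}

\subsection{Two examples showing the need for the hypotheses}

\subsubsection{Surfaces}
Theorem \ref{thm:main} is false for $n=1$. Labru\`ere found extra relations for the graphs $\widetilde D_k$ \cite{La}, and Wajnryb found one for $E_6$ \cite{Wa}.

\subsubsection{A triangle}
In the $A_2$ Milnor fibre of any dimension, take the matching spheres over the three sides of the triangle spanned by the critical values. Their graph is a $3$--cycle. With a suitable numbering, $\tau_{V_3}=\tau_{V_1}\tau_{V_2}\tau_{V_1}^{-1}$, and this relation fails even in the Coxeter quotient of $A_\Gamma$. So exactness cannot be dropped.

We do not obtain a presentation for configurations which are not exact, and the vanishing cycles of a general singularity are of this kind. There Theorem \ref{thm:main} applies only to exact subconfigurations, such as trees, and it does not replace Keating's theorem.

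\subsection*{Conventions}
Each Lagrangian sphere comes with a parametrisation, which is used to define its Dehn twist. Floer cohomology has $\Z/2$ coefficients, and $\Fuk(M)$ is the ungraded Fukaya category of closed exact Lagrangians \cite{S08}. Inequalities between vectors are coordinatewise.

\section{Proof of the main theorem}

\subsection{Twist actions}

We allow an arbitrary Coxeter matrix $(m_{ij})$ on a finite set $I$, as this will be useful in Section \ref{sec:cor}. Let $W$ and $A$ be its Coxeter and Artin groups, with generators $s_i$ and $\sigma_i$. For $J\subset I$, the generators indexed by $J$ generate subgroups $W_J$ and $A_J$, and a submonoid $A_J^+$ of $A$. Put $A^+=A_I^+$. We write $\ell$ both for the length function on $W$ and for the homomorphism $A\to\Z$ sending each $\sigma_i$ to $1$.

A reduced word for $w\in W$ defines an element $\bar w\in A^+$. If $w'\in W_Jw$, then $\bar w'\in A_J\bar w$, as one sees by factoring both through the shortest element of the coset. The set $J$ is \emph{spherical} if $W_J$ is finite. In that case $\Delta_J$ denotes the lift of the longest element of $W_J$, and by \cite{BS},
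\begin{equation}\label{eq:ore}
\text{for all } a,a'\in A_J \text{ there are } b,b'\in A_J^+\text{ with } ba=b'a'.
\end{equation}

For $i\ne j$ fix real numbers $a_{ij}=a_{ji}$, with $a_{ij}=2\cos(\pi/m_{ij})$ if $m_{ij}<\infty$ and $a_{ij}\geq2$ otherwise. Let $\R^I$ have basis $\{\alpha_i\}$ and the symmetric form with $(\alpha_i,\alpha_i)=2$ and $(\alpha_i,\alpha_j)=-a_{ij}$. The group $W$ acts by $s_iv=v-(v,\alpha_i)\alpha_i$. We use the following standard facts \cite{BB,Bou}.
\begin{itemize}
\item We have $w\alpha_i\geq0$ if $\ell(ws_i)>\ell(w)$, and $w\alpha_i\leq0$ otherwise.
\item The set $J$ is spherical if and only if the form is positive definite on $\R^J$.
\item If $J$ is spherical, the basis $\{\omega^J_j\}$ of $\R^J$ dual to $\{\alpha_j\}_{j\in J}$ consists of non-negative vectors. The closed cone which it spans meets each $W_J$--orbit in $\R^J$ exactly once. The stabiliser of a point $\sum\mu_j\omega_j^J$ of this cone is generated by the $s_j$ with $\mu_j=0$.
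\end{itemize}

Let $\cD$ be a triangulated category with a bounded $t$--structure, whose heart $\cH$ has finite length and finitely many simple objects. Suppose that each simple object $S$ has a \emph{colour} $i\in I$ and a \emph{weight} $d(S)>0$, and that every colour occurs. Setting $[S]=d(S)\alpha_i$ defines an additive class $[Y]\in\R^I$ for each $Y\in\cD$. Let $\cH_J$ consist of the objects of $\cH$ whose composition factors have colours in $J$, and let $\cD_J$ consist of the objects whose cohomology lies in $\cH_J$.

\begin{dfn}
A \emph{twist action} of $A$ on $\cD$ is a collection of exact autoequivalences $\sigma_i$ which satisfy the relations of $A$ on isomorphism classes of objects, such that:
\begin{enumerate}
\item[(T1)] $\sigma_iS\cong S[-1]$ if $S$ is simple of colour $i$, and $\sigma_iS\in\cH$ if $S$ is simple of another colour;
\item[(T2)] for each $Y$ there is a morphism $Y\to\sigma_iY$ whose cone lies in $\cD_{\{i\}}$;
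\item[(T3)] $[\sigma_iY]=s_i[Y]$ for each $Y$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{thm:positive}
For any twist action, an element $g\in A$ lies in $A^+$ if and only if $g\cD^{\geq0}\subset\cD^{\geq0}$. In particular, if $gS\cong S$ for all simple objects $S$, then $g=1$.
\end{thm}

The second statement follows from the first, applied to $g$ and $g^{-1}$. One direction of the first is immediate from (T1): each $b\in A^+$ preserves $\cD^{\geq0}$. Consequently the functor $B\mapsto H^0(bB)$ is left exact on $\cH$, and $H^0(bY)\cong H^0(bH^0Y)$ for $Y\in\cD^{\geq0}$. We also note that (T2) gives
\begin{equation}\label{eq:outside}
[H^k(aY)]-[H^kY]\in\R^J\qquad\text{for all } a\in A_J,\ Y\in\cD,\ k\in\Z.
\end{equation}
In particular $A_J$ preserves $\cD_J$.

The next lemma is familiar for preprojective algebras; compare \cite{BKT}.

\begin{lma}\label{lma:tilt}
Let $J\subset I$ and $w\in W_J$. Let $B\in\cH$ and $Y\in\cD^{\geq0}$.
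\begin{enumerate}
\item[(a)] We have $\bar w\cH\subset\cD^{[0,1]}$. There is a subobject $N\subset B$ with $B/N\in\cH_J$, such that $\bar wN\cong H^0(\bar wB)$ and $\bar w(B/N)\in\cH_J[-1]$.
\item[(b)] Every subobject $N'\subset B$ satisfies $w[N']\leq[H^0(\bar wB)]$.
\item[(c)] If $H^0Y$ has no simple subobject with colour in $J$, then $\bar w^{-1}Y\in\cD^{\geq0}$.
\item[(d)] If $\sigma_i^{-1}Y\in\cD^{\geq0}$, then $H^0Y$ has no simple subobject of colour $i$, and $H^0Y$ embeds into $H^0(\sigma_iY)$.
\end{enumerate}
\end{lma}

\begin{proof}
(a) Suppose that $\bar w\cH\subset\cD^{[0,1]}$. Taking orthogonals gives $\bar w^{-1}\cH\subset\cD^{[-1,0]}$. Apply $\bar w^{-1}$ to the truncation triangle of $\bar wB$. We get a triangle $N\to B\to Q$ with $N\in\cD^{[-1,0]}$ and $Q\in\cD^{[0,1]}$, and its long exact sequence shows that $N,Q\in\cH$. By \eqref{eq:outside}, $H^1(\bar wB)$ lies in $\cH_J$, and hence so does $Q$. This proves the second assertion for $w$. In particular, if $S$ is simple of colour $i$, then
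\begin{equation}\label{eq:simple}
\bar wS\in\cH\ \text{ if } w\alpha_i\geq0,\qquad \bar wS\in\cH_J[-1]\ \text{ if } w\alpha_i\leq0 .
\end{equation}
Now let $\ell(ws_i)>\ell(w)$. By (T1) and \eqref{eq:simple}, $\bar w\sigma_i$ sends simple objects of colour $i$ into $\cH[-1]$, and all other simple objects into $\bar w\cH$. So $\bar w\sigma_i\cH\subset\cD^{[0,1]}$, and (a) follows by induction on $\ell(w)$.

(b) We have $w[N']=[H^0(\bar wN')]-[H^1(\bar wN')]$, and $H^0(\bar wN')$ embeds into $H^0(\bar wB)$.

(c) The object $\bar w^{-1}Y$ lies in $\cD^{\geq0}$ if and only if $\Hom(\bar wS[k],Y)=0$ for all simple $S$ and all $k\geq1$. By \eqref{eq:simple}, this group can be non-zero only if $k=1$ and $\bar wS[1]\in\cH_J$. It then equals $\Hom(\bar wS[1],H^0Y)$, which vanishes by assumption.

(d) For $S$ simple of colour $i$, we have $\Hom(S,H^0Y)=\Hom(S[1],\sigma_i^{-1}Y)=0$. The kernel of the map $H^0Y\to H^0(\sigma_iY)$ given by (T2) lies in $\cH_{\{i\}}$, so it is zero.
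\end{proof}

\subsection{Sources and cells}

For $X\in\cD$, put
\[
\Omega(X)=\{g\in A: gX\in\cD^{\geq0}\}.
\]
This set is closed under left multiplication by $A^+$. We regard it as a graph, with an edge of colour $i$ between $g$ and $\sigma_ig$. Call $c\in\Omega(X)$ a \emph{$J$--source} if $\sigma_i^{-1}c\notin\Omega(X)$ for all $i\in J$. By Lemma \ref{lma:tilt}(c) and (d), this means that $H^0(cX)$ has simple subobjects of every colour in $J$.

\begin{lma}\label{lma:source}
Let $J\subset I$ be any subset, and let $c$ be a $J$--source. The elements of $\Omega(X)$ which are joined to $c$ by paths with colours in $J$ are precisely those of $A_J^+c$.
\end{lma}

\begin{proof}
It suffices to show that if $b\in A_J^+$, $i\in J$ and $\sigma_i^{-1}bc\in\Omega(X)$, then $\sigma_i^{-1}b\in A_J^+$. We use induction on $\ell(b)$. As $c$ is a source, $b\neq1$, so $b\in\sigma_jA_J^+$ for some $j\in J$. We may assume that $j\neq i$. By Lemma \ref{lma:tilt}(d) and (c), $\bar w^{-1}bc\in\Omega(X)$ for all $w\in W_{\{i,j\}}$.

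Let $w_r=s_js_is_j\cdots$ have $r$ letters. We know that $\bar w_1^{-1}b\in A_J^+$, and repeated use of the induction hypothesis gives $\bar w_r^{-1}b\in A_J^+$ for every integer $1\le r\leq m_{ij}$. This forces $r\leq\ell(b)$, so $m_{ij}$ is finite. For $r=m_{ij}$, the braid relation gives $b\in\bar w_rA_J^+\subset\sigma_iA_J^+$.
\end{proof}

Let $G$ be the direct sum of the simple objects. For $m\geq0$ put
\[
\Omega_m=\Omega(G[-m])=\{g\in A: g\cD^{\geq m}\subset\cD^{\geq0}\}.
\]
These sets increase with $m$ and exhaust $A$. The identity is an $I$--source of $\Omega_0$. By Lemma \ref{lma:source}, Theorem \ref{thm:positive} will follow once we know that $\Omega_0$ is connected. We will prove this by pushing paths from $\Omega_m$ into $\Omega_{m-1}$.

Fix $m\geq1$. For $g\in\Omega_m$, set
\[
B(g)=H^0(gG[-m]),\qquad x(g)=[B(g)]\geq0 .
\]
Then $g\in\Omega_{m-1}$ if and only if $x(g)=0$.

\begin{dfn}
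For $J$ spherical and $g\in\Omega_m$, the \emph{cell} $[J,g]$ is the set $A_Jg\cap\Omega_m$, labelled by $J$. The \emph{faces} of a cell $\nu=[J,g]$ are the cells $[K,g']$ with $K\subset J$ and $g'\in\nu$. Two cells are \emph{adjacent} if one is a face of the other.
\end{dfn}

\begin{lma}\label{lma:cell}
Each cell $\nu=[J,g]$ contains a unique $J$--source $c$, and $\nu=A_J^+c$.
\end{lma}

\begin{proof}
By \eqref{eq:ore}, any two elements of $\nu$ are joined by a path with colours in $J$. By Lemma \ref{lma:source}, it is enough to find a source, and for this it is enough to bound $\ell$ from below on $\nu$.

Let $G_J$ be the sum of the simple objects with colours in $J$. The identity is a $J$--source of $\Omega(G_J)$, so \eqref{eq:ore} and Lemma \ref{lma:source} give $\Omega(G_J)\cap A_J=A_J^+$. By \eqref{eq:simple},
\begin{equation}\label{eq:delta}
\Delta_J\cH_J\subset\cH_J[-1].
\end{equation}
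Hence $\Delta_J^kG_J\in\cD^{\geq k}$ for $k\ge0$. Fix $k$ so large that $\cD^{\geq k}\subset g\cD^{\geq m}$. If $a\in A_J$ and $ag\in\Omega_m$, then $a\Delta_J^kG_J\in\cD^{\geq0}$. So $a\Delta_J^k\in A_J^+$, and $\ell(a)\geq-k\ell(\Delta_J)$.
\end{proof}

\subsection{Heights}

For $J$ spherical, let
\[
\pi_Jv=v-\sum_{j\in J}(v,\alpha_j)\,\omega_j^J
\]
be the projection of $\R^I$ along $\R^J$ onto the orthogonal complement of $\R^J$. We have $\pi_J\alpha_i=0$ for $i\in J$, and $\pi_J\alpha_i\geq\alpha_i$ for $i\notin J$. The \emph{height} of the cell $[J,g]$ is the vector $\pi_Jx(g)\geq0$. By \eqref{eq:outside} it depends only on the cell, and it agrees with $x(g)$ in the coordinates outside $J$.

Order $\R^I$ lexicographically, and write $\prec$ for this order. It refines the coordinatewise order. All heights lie in the monoid generated by the finitely many non-negative vectors $\pi_J[S]$, so they are well ordered by $\prec$. We say that two cells are \emph{joined below $y$} if they are connected by a sequence of adjacent cells, all of height $\prec y$.

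Suppose that $\nu=[J,g]$ has height $y$. For $K\subset J$, and for spherical $L\supset J$, we have
\begin{align}
\text{height of }[K,g]&=y+\sum_{j\in J\setminus K}\big(x_j(g)-y_j\big)\,\pi_K\alpha_j,\label{eq:down}\\
\text{height of }[L,g]&=y-\sum_{i\in L\setminus J}(y,\alpha_i)\,\omega_i^L.\label{eq:up}
\end{align}
We deal first with the cells which have $\nu$ as a face.

\begin{lma}\label{lma:up}
Let $\nu=[J,g]$ have height $y$, and put $U=\{i:(y,\alpha_i)>0\}$. Then $J\cup U$ is spherical. If $U$ is empty, every cell of height $\prec y$ adjacent to $\nu$ is a face of $\nu$. Otherwise $\hat\nu=[J\cup U,g]$ has height $\prec y$, and every cell of height $\prec y$ adjacent to $\nu$ is joined to $\hat\nu$ below $y$.
\end{lma}

\begin{proof}
Let $K$ be a connected component of the Coxeter diagram on $J\cup U$. If $K$ misses $U$, it is contained in $J$. Otherwise, let $\theta$ be the least eigenvalue of the Gram matrix of $\{\alpha_j\}_{j\in K}$. By the Perron--Frobenius theorem it has an eigenvector $z\in\R^K$ with positive entries. We have $(y,\alpha_j)\geq0$ for all $j\in K$, strictly for some $j$. We also have $y\geq0$, and $(z,\alpha_i)\leq0$ for $i\notin K$. Thus
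\[
0<(y,z)\leq\theta\sum_{j\in K}y_jz_j .
\]
So $\theta>0$, and $K$ is spherical. This proves the first statement.

By \eqref{eq:up}, the height of $[L,g]$ is $\geq y$ if $L$ misses $U$, and is $\prec y$ if $J\subsetneq L\subset J\cup U$. So if $[L,g]$ has height $\prec y$, then $L$ meets $U$, and $[L,g]$ is joined below $y$ to $\hat\nu$ through $[J\cup(L\cap U),g]$. Finally, any face of $\nu$ is a face of $\hat\nu$.
\end{proof}

We turn to faces. Fix a cell $\nu=[J,c]$ with source $c$ and height $y$. Write $\omega_j=\omega_j^J$, and let $C$ be the closed cone spanned by these vectors. Call $g\in\nu$ \emph{low} if $x_j(g)<y_j$ for some $j$, which necessarily lies in $J$. Call $\nu$ \emph{balanced} if it has no low element.

For $g\in\nu$, define its \emph{apartment} $\Ap(g)=\{\bar wg:w\in W_J\}\subset\nu$, and the finite set
\[
\Pi_g=\{[N]-y:\ N\subset B(g),\ B(g)/N\in\cH_J\}\subset\R^J .
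\]
As $W_J$ fixes $y$, Lemma \ref{lma:tilt}(a) and (b) say that for $w\in W_J$,
\begin{equation}\label{eq:max}
x(\bar wg)-y\ \text{ belongs to } w\Pi_g,\ \text{ and is $\geq$ every element of } w\Pi_g .
\end{equation}
So the convex function $f_g(\xi)=\max_{p\in\Pi_g}(\xi,p)$ on $\R^J$ satisfies
\begin{equation}\label{eq:f}
f_g(w^{-1}\mu)=\sum_{j\in J}\mu_j\big(x_j(\bar wg)-y_j\big)\qquad\text{for }\mu=\sum_{j\in J}\mu_j\omega_j\in C .
\end{equation}
Moreover, Lemma \ref{lma:tilt}(d) and left exactness give, for all $w\in W_J$ and $i\in J$,
\begin{equation}\label{eq:fold}
B(\bar wg)\hookrightarrow B(\bar w\sigma_ig)\qquad\text{whenever }\sigma_i^{-1}g\in\nu .
\end{equation}

\begin{lma}\label{lma:faces}
\begin{enumerate}
\item[(a)] Any two faces of $\nu$ of height $\prec y$ are joined below $y$.
\item[(b)] The cell $\nu$ has a face of height $\prec y$ if and only if it is not balanced. This happens if and only if $\Ap(c)$ contains a low element.
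\end{enumerate}
\end{lma}

\begin{proof}
For low $g$, put $K(g)=\{j\in J:x_j(g)\geq y_j\}$. By \eqref{eq:down}, the face $[K,g]$ has height $\prec y$ whenever $K(g)\subset K\subsetneq J$. Conversely, if $[K,g]$ is a face of height $\prec y$, then $x_j(g)<y_j$ for some $j\in J\setminus K$. So $g$ is low, and $[K,g]$ is joined below $y$ to $[K(g),g]$ through $[J\setminus\{j\},g]$.

Say that low elements $g$ and $g'$ are \emph{linked} if $g'\in A_{J\setminus\{j\}}g$ for some $j$ with $x_j(g)<y_j$. Then $x_j(g')=x_j(g)$, and $[K(g),g]$ and $[K(g'),g']$ are both faces of $[J\setminus\{j\},g]$. Consider the equivalence relation on low elements generated by linking. It remains to show that all low elements are equivalent, and that $\Ap(c)$ contains one if $\nu$ does.

First take a single apartment $\Ap(g)$. By \eqref{eq:f}, $\bar wg$ is low exactly when the chamber $w^{-1}C$ meets the convex set $O=\{f_g<0\}$. Suppose that $w^{-1}C$ and $w'^{-1}C$ share a point $\xi\in O$. Then $w\xi=w'\xi$; call this point $\mu$. By \eqref{eq:f}, there is a $j$ with $\mu_j>0$ and $x_j(\bar wg)<y_j$. As $w'w^{-1}$ fixes $\mu$, it lies in $W_{J\setminus\{j\}}$, so $\bar wg$ and $\bar w'g$ are linked. Since $O$ is connected and is covered by finitely many closed chambers, all low elements of $\Ap(g)$ are equivalent.

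Now suppose that $g\neq c$, and choose $i\in J$ with $\sigma_i^{-1}g\in\nu$. The elements of $\Ap(g)$ come in pairs $\bar wg$, $\bar w\sigma_ig$, where $\ell(ws_i)>\ell(w)$. If the second member of a pair is low, then so is the first, by \eqref{eq:fold}. The first member equals $\overline{ws_i}\,(\sigma_i^{-1}g)$, so it lies in $\Ap(\sigma_i^{-1}g)$. Hence, if $\Ap(g)$ contains a low element, it shares one with $\Ap(\sigma_i^{-1}g)$. By induction on $\ell(g)$, every low element of every apartment is equivalent to a low element of $\Ap(c)$. This finishes the proof, since $g\in\Ap(g)$.
\end{proof}

Adjacent cells can have the same height. The following lemma handles this.

\begin{lma}\label{lma:ties}
Suppose that a face of $\nu$ also has height $y$. Then this face is balanced if and only if $\nu$ is.
\end{lma}

\begin{proof}
If $\nu$ is balanced, then so is the face. For the converse, consider the balanced faces $\nu'=[K,c']$ of $\nu$ which have height $y$, where $c'$ is the source of $\nu'$. Choose one with $|K|$ minimal, and subject to this with $\ell(c')$ minimal. For all $h\in\nu'$ we then have
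\begin{equation}\label{eq:strict}
x_j(h)=y_j\ \text{ for } j\notin K,\qquad x_j(h)>y_j\ \text{ for } j\in K .
\end{equation}
Indeed, if $x_j(h)=y_j$ for some $j\in K$, then by \eqref{eq:down} the cell $[K\setminus\{j\},h]$ would be a smaller balanced face of height $y$.

Let $E\subset\R^J$ be the span of the $\omega_j$ with $j\in J\setminus K$, that is, the orthogonal complement of $\R^K$. Put $\mu=\sum_{j\in J\setminus K}\omega_j$. Choose $u\in W_J$ of maximal length such that $g=\bar u^{-1}c'$ lies in $\nu$.

The chambers containing $u^{-1}\mu$ are the $u'^{-1}C$ with $u'\in W_Ku$. They cover a neighbourhood of $u^{-1}\mu$, and the corresponding elements $\bar u'g$ lie in $\nu'$. By \eqref{eq:f} and \eqref{eq:strict}, on this neighbourhood $f_g$ is non-negative and vanishes exactly along $u^{-1}E$. By convexity, $f_g\geq0$ on all of $\R^J$, and its zero set is contained in $u^{-1}E$. In particular $\Ap(g)$ has no low element. If $g=c$, we are done by Lemma \ref{lma:faces}(b).

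Suppose that $g\neq c$, and choose $i\in J$ with $\sigma_i^{-1}g\in\nu$. By the maximality of $u$, we have $u=ws_i$ with $\ell(w)<\ell(u)$. Then $c'=\bar w\sigma_ig$. Put $c''=\bar wg$. By \eqref{eq:fold}, $B(c'')$ embeds into $B(c')$, and $c''$ is not low, so
\[
y\leq x(c'')\leq x(c').
\]
It follows that $x_j(c'')=y_j$ for $j\notin K$, and hence that $f_g(w^{-1}\mu)=0$. Thus $r\mu\in E$, where $r=uw^{-1}$ is the reflection in the root $w\alpha_i$.

If $r\mu=\mu$, then $r\in W_K$, so $u$ is not the shortest element of $W_Ku$. Then $\ell(s_ju)<\ell(u)$ for some $j\in K$, and $\sigma_j^{-1}c'=\overline{s_ju}\,g$ lies in $\nu$. This is impossible, as $c'$ is a $K$--source. So $r\mu-\mu$ is a non-zero multiple of $w\alpha_i$ which lies in $E$. Therefore $r$ fixes $\R^K$ pointwise.

By \eqref{eq:max} and \eqref{eq:strict}, $x(c')-y=up\in\R^K$ for some $p\in\Pi_g$. Using \eqref{eq:max} again,
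\[
x(c'')-y\ \geq\ wp\ =\ rup\ =\ up\ =\ x(c')-y .
\]
So the embedding $B(c'')\hookrightarrow B(c')$ is an isomorphism. It follows that $c''$ is a $K$--source, that $[K,c'']$ has height $y$, and that $x(\bar vc'')=x(\bar vc')$ for all $v\in W_K$. By Lemma \ref{lma:faces}(b), applied to $[K,c'']$, this face is balanced. But $\ell(c'')=\ell(c')-1$, which contradicts the choice of $\nu'$.
\end{proof}

\subsection{Lowering a path}

\begin{prp}\label{prp:lower}
If two elements $g,g'\in\Omega_{m-1}$ are joined by a path in $\Omega_m$, then they are joined by a path in $\Omega_{m-1}$.
\end{prp}

\begin{proof}
If $h\in\Omega_m$, then $[\emptyset,h]$ and $[\emptyset,\sigma_ih]$ are faces of $[\{i\},h]$. So there is a sequence of adjacent cells from $[\emptyset,g]$ to $[\emptyset,g']$. Both of its ends have height $0$. Choose such a sequence whose largest height $y$ is as small as possible. We claim that $y=0$.

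Suppose not. Let $\nu_1,\dots,\nu_t$ be a maximal run of cells of height $y$, lying between cells $\nu_0$ and $\nu_{t+1}$ of height $\prec y$. It suffices to join $\nu_0$ to $\nu_{t+1}$ below $y$, since doing so for every run contradicts the choice of $y$. The set $U$ of Lemma \ref{lma:up} depends only on $y$.

If $U\neq\emptyset$, then $\hat\nu_1,\dots,\hat\nu_t$ is a sequence of adjacent cells of height $\prec y$. Its ends are joined below $y$ to $\nu_0$ and $\nu_{t+1}$, by Lemma \ref{lma:up}.

If $U=\emptyset$, then $\nu_0$ is a face of $\nu_1$, and $\nu_{t+1}$ is a face of $\nu_t$. So $\nu_1$ is not balanced, and by Lemma \ref{lma:ties} none of $\nu_1,\dots,\nu_t$ is. For $1\leq k<t$, the smaller of $\nu_k$ and $\nu_{k+1}$ therefore has a face of height $\prec y$, which is a face of both. Lemma \ref{lma:faces}(a), applied in $\nu_1,\dots,\nu_t$ in turn, joins $\nu_0$ to $\nu_{t+1}$ below $y$. This proves the claim.

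Now let $[J,h]$ be a cell of height $0$. Then $B(h)\in\cH_J$, so $B(\Delta_Jh)=0$ by \eqref{eq:delta}. Thus the cell meets $\Omega_{m-1}$. By \eqref{eq:ore}, any two of its elements which lie in $\Omega_{m-1}$ are joined in $\Omega_{m-1}$. Consecutive cells of our sequence share such an element, so $g$ and $g'$ are joined in $\Omega_{m-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Any $g\in\Omega_0$ is joined to $1$ by a path in the Cayley graph of $A$, and this path lies in some $\Omega_m$. By Proposition \ref{prp:lower}, applied $m$ times, $g$ is joined to $1$ in $\Omega_0$. By Lemma \ref{lma:source}, $g\in A^+$.
\end{proof}

\subsection{Spherical objects}

Let $\Gamma$ be a finite graph without loops, with $a_{ij}$ edges between $i$ and $j$. A \emph{$\Gamma$--category} is a $\Z$--graded, cohomologically unital $A_\infty$--category $\cA$ over a field, with objects $S_i$ indexed by the vertices, such that on cohomology:
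\begin{itemize}
\item $\Hom^*(S_i,S_i)$ is one-dimensional in degrees $0$ and $2$, and zero in other degrees;
\item for $i\neq j$, the space $\Hom^*(S_i,S_j)$ has dimension $a_{ij}$ and lies in degree $1$;
\item the products $\Hom^1(S_j,S_i)\otimes\Hom^1(S_i,S_j)\to\Hom^2(S_i,S_i)$ are perfect pairings.
\end{itemize}
Nothing is assumed about the higher products. Let $\cD=H^0(\mathrm{Tw}\,\cA)$. Each $S_i$ is a spherical object of $\cD$, so the twist functor
\begin{equation}\label{eq:twist}
T_iY=\Cone\big(\hom(S_i,Y)\otimes S_i\to Y\big)
\end{equation}
is an equivalence. Its inverse is $Y\mapsto\Cone\big(Y\to\hom(Y,S_i)^\vee\otimes S_i\big)[-1]$, and the $T_i$ satisfy the relations of $A_\Gamma$; see \cite[Section 2]{ST} and \cite[Section 5]{S08}.

\begin{lma}\label{lma:action}
The extension closure $\cH$ of the $S_i$ is the heart of a bounded $t$--structure on $\cD$, with simple objects $S_i$. If $S_i$ is given colour $i$ and weight $1$, the $T_i$ form a twist action of $A_\Gamma$.
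\end{lma}

\begin{proof}
The first statement is standard, and we recall the reason. Write an object as an iterated extension of shifts of the $S_i$, with as few factors as possible. If a factor $S_i[k]$ is followed by $S_j[l]$ with $l>k$, the connecting map $S_j[l]\to S_i[k+1]$ is zero or invertible. It is not invertible, by minimality, so the two factors can be exchanged. We can thus arrange the shifts in decreasing order, which provides the truncation triangles. The required orthogonality holds because there are no morphisms of negative degree between the $S_i$. Any non-zero subobject of $S_i$ in $\cH$ contains some $S_j$, and the resulting map $S_j\to S_i$ is invertible; so $S_i$ is simple.

By \eqref{eq:twist}, $T_iS_i\cong S_i[-1]$, and for $j\neq i$ there is a triangle $S_j\to T_iS_j\to S_i^{\oplus a_{ij}}$. This gives (T1) and (T3), and (T2) is immediate.
\end{proof}

\begin{cor}\label{cor:shift}
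Suppose that $\Gamma$ is connected, and that $g\in A_\Gamma$ sends each $S_i$ to a shift of itself. Then $g$ or $g^{-1}$ lies in $A_\Gamma^+$. If $g\neq1$, then $\Gamma$ is a Dynkin diagram of type $A$, $D$ or $E$.
\end{cor}

\begin{proof}
For adjacent vertices, $\Hom^*(S_i,S_j)$ is non-zero and lies in a single degree, so $S_i$ and $S_j$ are shifted by the same amount. Replacing $g$ by its inverse if necessary, we have $gS_i\cong S_i[-k]$ for all $i$, with $k\geq0$. By Theorem \ref{thm:positive}, $g\in A_\Gamma^+$, and $g=1$ if $k=0$. If $k>0$, then $H^0(gG)=0$. Lemma \ref{lma:tilt}(c) and Theorem \ref{thm:positive} then give $\bar w^{-1}g\in A_\Gamma^+$ for all $w\in W$. So $\ell(w)\leq\ell(g)$ for all $w$, and $W$ is finite.
\end{proof}

\subsection{From Lagrangian spheres to spherical objects}

Let $\{V_i\}$ be an exact configuration in $(M^{2n},\lambda)$ with graph $\Gamma$, where $n\geq2$. A small neighbourhood $P$ of $\bigcup V_i$ is a plumbing of disc cotangent bundles. It retracts onto $\bigcup V_i$, and it carries a Liouville form $\lambda_P$ which vanishes on each $V_i$. Exactness of the configuration means that $\lambda-\lambda_P$ is exact on $P$. After adding to $\lambda$ an exact form supported in the interior of $M$, we may assume that $P$ is a Liouville subdomain. The Floer cohomology groups of closed exact Lagrangians in $P$, with their products and units, are then the same in $P$ as in $M$ \cite[Lemma 7.2]{AS}. We choose the Dehn twists to be supported in $P$.

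\begin{lma}\label{lma:floer}
We have $c_1(P)=0$, and the $V_i$ admit gradings. For a suitable choice of these, the subcategory of the graded Fukaya category of $P$ on the $V_i$ has a minimal model $\cA$ which admits a second grading making it a $\Gamma$--category. If $n=2$, the two gradings can be taken to be the same.
\end{lma}

\begin{proof}
The group $H^2(P)$ is the sum of the groups $H^2(V_i)$, and $TP|_{V_i}\cong TV_i\otimes\mathbb{C}$ is stably trivial. So $c_1(P)=0$. Choose a quadratic complex volume form on $P$, and gradings of the simply connected Lagrangians $V_i$. Orient the edges of $\Gamma$. An edge $e$ from $i$ to $j$ gives a generator of $CF(V_i,V_j)$ of some degree $\delta_e$, and a generator of $CF(V_j,V_i)$ of degree $n-\delta_e$.

For each edge $e$, there is a map $u\colon P\to\R/\Z$ with real lifts $u_i$ along the $V_i$, such that the lifts differ by $1$ at the intersection point $e$ and agree at all other intersection points. Multiply the volume form by $\exp(2\pi\sqrt{-1}\,u)$, and add $u_i$ to the grading of $V_i$. This changes $\delta_e$ by $\pm1$ and fixes the other $\delta_{e'}$. Taking integer combinations of these changes, we can realise every integer vector $\delta=(\delta_e)$, and the degree of each generator of each Floer complex is an affine function of $\delta$.

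The $A_\infty$--operations over $\Z/2$ do not depend on these choices. So the subcategory is graded by the group of affine functions of $\delta$, with $\mu^d$ of constant degree $2-d$. The passage to a strictly unital minimal model $\cA$ \cite[Sections 1 and 2]{S08} respects this grading. In $\cA$, the endomorphisms of $V_i$ form $H^*(S^n)$, in the constant degrees $0$ and $n$. For $i\neq j$ the intersection points form a basis of the morphism space, because no two of their degrees differ by a constant.

Evaluate all degrees at the point where every $\delta_e$ equals $n/2$. The units, the intersection points and the top classes then have degrees $0$, $n/2$ and $n$. We define the second grading by giving them degrees $0$, $1$ and $2$. If $n=2$, this is one of the gradings above. If $n\geq3$ and $d\geq3$, then $\mu^d$ vanishes when an input is a unit, and otherwise its output has degree at least
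\[
\frac{dn}{2}+2-d\ =\ n+\frac{(d-2)(n-2)}{2}\ >\ n .
\]
So only $\mu^2$ is non-zero, and it respects the second grading. In both cases the required pairings are perfect, by Poincar\'e duality in Floer cohomology \cite[Section 12]{S08}.
\end{proof}

Write $S_i$ for $V_i$ regarded as an object of this $\Gamma$--category, and let $\cD$ be the associated triangulated category.

\begin{prp}\label{prp:transfer}
Let $g\in A_\Gamma$. If $\rho(g)(V_i)$ is isomorphic to $V_i$ in $\Fuk(M)$, then $gS_i$ is isomorphic to a shift of $S_i$ in $\cD$.
\end{prp}

\begin{proof}
Choose a word for $g$, and let $\Phi$ be the corresponding product of Dehn twists. By \cite[Corollary 17.17]{S08}, a Dehn twist acts on objects of the graded Fukaya category of $P$ as the algebraic twist in the same sphere. So $\Phi(V_i)$ is isomorphic to the twisted complex over $\cA$ obtained from $V_i$ by applying \eqref{eq:twist} and its inverse according to the word. In characteristic two these formulae involve no signs. Once degrees are forgotten, they therefore produce the same twisted complex for both gradings of $\cA$. This gives isomorphisms of ungraded vector spaces
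\[
HF(V_i,\Phi(V_i))\cong\Hom^*_{\cD}(S_i,gS_i),\qquad HF(\Phi(V_i),V_i)\cong\Hom^*_{\cD}(gS_i,S_i),
\]
compatible with the products into $HF(V_i,V_i)\cong\Hom^*_\cD(S_i,S_i)$.

By hypothesis, there are elements of these two spaces whose product is the unit. As $\Hom^0_\cD(S_i,S_i)=\Z/2$, some pair of their homogeneous components also has this product. So a shift of $S_i$ is a retract of $gS_i$. The degree zero endomorphism ring of $gS_i$ is $\Z/2$, so this retract is all of $gS_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that $\rho(g)(V_i)\cong V_i$ in $\Fuk(M)$ for all $i$. By Proposition \ref{prp:transfer} and Corollary \ref{cor:shift}, $g$ or $g^{-1}$ lies in $A_\Gamma^+$, and $g=1$ unless $\Gamma$ is a Dynkin diagram. This proves the second statement.

Now suppose that $\rho(g)=1$. Then $\rho(g)(V_i)$ is Lagrangian isotopic to $V_i$. The isotopy is exact because $H^1(S^n)=0$, so the previous paragraph applies, and we may assume that $g\in A_\Gamma^+$. By \cite[Theorem 1.4]{BGZ}, in a Liouville manifold of dimension at least four, no non-empty product of right-handed Dehn twists is isotopic to the identity through compactly supported symplectomorphisms. Applying this to the completion of $M$ gives $g=1$.
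\end{proof}

\begin{rmk}
For a plumbing along a disconnected graph, apply the theorem to each component. Also, if $n=2$, $2c_1(M)=0$, and the $V_i$ can be graded so that all intersection points have degree one, then they already form a $\Gamma$--category in the graded Fukaya category of $M$. The same proof then works without exactness.
\end{rmk}

\section{Some corollaries}\label{sec:cor}

\subsection{Comparing dimensions}

Theorem \ref{thm:main} extends Keating's comparison to fibres of higher dimension, where it becomes an equivalence.

\begin{cor}
Two exact configurations with the same connected graph, in Liouville domains of any dimensions at least four, have the same relations between their Dehn twists. In particular, a Lefschetz stabilisation of such a configuration neither creates nor destroys a relation.
\end{cor}

For trees, we can also say exactly when the first stabilisation destroys a relation.

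\begin{cor}
Let $\Sigma$ be a plumbing of $T^*S^1$s along a tree $\Gamma$, and let $M$ be any Lefschetz stabilisation of it. The twists in the $v_i$ and in the $V_i$ satisfy the same relations if and only if $\Gamma$ has type $A$ or $D$.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, the question is whether $A_\Gamma\to\Mod(\Sigma,\partial)$ is injective. It is injective in types $A$ and $D$ \cite{PV}. Any other tree has a full subgraph of type $\widetilde D_k$ or $E_6$. The Artin group of this subgraph embeds into $A_\Gamma$ \cite{vdL}, and it does not inject into the mapping class group \cite{La,Wa}.
\end{proof}

\subsection{Arbitrary Artin groups}

The construction in the next proof is a version of the unfoldings of Crisp and Paris \cite{Cr,Pa}, with the weights used in \cite{HL,O1}. The conclusion can also be deduced from \cite{O2}.

\begin{lma}\label{lma:unfold}
Every Artin group $A$ of finite rank embeds into $A_\Gamma$ for some finite graph $\Gamma$.
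\end{lma}

\begin{proof}
For each pair $e=\{i,j\}$ with $m_{ij}\geq3$, define a symmetric matrix $R_e$. If $m_{ij}$ is finite, it is the adjacency matrix of the path with $m_{ij}-1$ vertices. Otherwise it is the $1\times1$ matrix $(2)$. It has a positive eigenvector $d_e$, with eigenvalue $a_{ij}=2\cos(\pi/m_{ij})$ or $a_{ij}=2$ respectively.

Let $Q$ be the product of the index sets of these matrices, and put $d(q)=\prod_ed_e(q_e)$ for $q\in Q$. The graph $\Gamma$ has vertex set $I\times Q$. If $e=\{i,j\}$ is as above, and $q$ and $q'$ agree away from the coordinate $e$, join $(i,q)$ to $(j,q')$ by $R_e(q_e,q'_e)$ edges. There are no other edges.

When $3\leq m_{ij}<\infty$, the full subgraph on $\{i,j\}\times Q$ is a disjoint union of diagrams of type $A_{m_{ij}-1}$, each bipartitioned by $i$ and $j$. These diagrams have Coxeter number $m_{ij}$. So $\sigma_i\mapsto\prod_q\sigma_{(i,q)}$ defines a homomorphism $A\to A_\Gamma$; see \cite[Section 5]{BS}.

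Take any $\Gamma$--category, for instance the one given by Lemma \ref{lma:floer}. Give $S_{(i,q)}$ colour $i$ and weight $d(q)$. Distinct simple objects of the same colour are orthogonal. Hence $\sigma_i$ shifts those of colour $i$ by $[-1]$. For $j\neq i$, it sends $S_{(j,q)}$ to an object of $\cH$, namely an extension of the sum of its neighbours of colour $i$, with multiplicity, by $S_{(j,q)}$. By the eigenvector equation, this object has class $d(q)(\alpha_j+a_{ij}\alpha_i)$. So (T1) and (T3) hold, and (T2) is clear. By Theorem \ref{thm:positive}, $A$ acts faithfully, and so $A\to A_\Gamma$ is injective.
\end{proof}

\begin{cor}\label{cor:all}
For every Artin group $A$ of finite rank and every $n\geq2$, there is a simply connected Weinstein domain $M^{2n}$ and an embedding $A\hookrightarrow\pi_0\Symp^c(M)$. Each standard generator maps to a product of Dehn twists in disjoint spheres, and $A$ acts faithfully on the isomorphism classes of objects of $\Fuk(M)$.
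\end{cor}

\begin{proof}
Take $\Gamma$ as in Lemma \ref{lma:unfold}, and add a vertex joined to every other vertex by two edges. The new graph is connected and is not a Dynkin diagram, and its Artin group is the free product $A_\Gamma*\Z$. Plumb $T^*S^n$s along it, and attach Weinstein $2$--handles to kill the fundamental group. Now apply Theorem \ref{thm:main}.
\end{proof}

\subsection{Dimension four}

For $n=2$, the square of a Dehn twist is smoothly isotopic to the identity \cite{S99}. The kernel of the map from $A_\Gamma$ to its Coxeter group is normally generated by the $\sigma_i^2$, so we get the following.

\begin{cor}
In the situation of Theorem \ref{thm:main} with $n=2$, the pure Artin group of $\Gamma$ embeds into the kernel of $\pi_0\Symp^c(M)\to\pi_0\mathrm{Diff}^c(M)$.
\end{cor}

Finally, graded Floer cohomology decides whether a product of the twists can be rewritten without inverses.

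\begin{cor}
Let $P$ be a plumbing of $T^*S^2$s along a graph $\Gamma$, graded so that all intersection points have degree one. Let $\Phi$ be a product of the twists $\tau_{V_i}^{\pm1}$, with the grading which is trivial near $\partial P$. Then $\Phi$ is isotopic to a product of positive powers of the $\tau_{V_i}$, possibly empty, if and only if
\[
HF^k(V_j,\Phi(V_i))=0\qquad\text{for all } i,j \text{ and all } k<0 .
\]
\end{cor}

\begin{proof}
Write $\Phi=\rho(g)$. By Theorem \ref{thm:main}, the first condition says that $g\in A_\Gamma^+$. By Lemma \ref{lma:floer} and \cite[Corollary 17.17]{S08}, the groups displayed are $\Hom^k_\cD(S_j,gS_i)$. They vanish exactly when every $gS_i$ lies in $\cD^{\geq0}$. Now apply Theorem \ref{thm:positive}.
\end{proof}

\end{document}
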